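\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[colorlinks,linkcolor={black},citecolor={blue}]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathbb V}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\rmd}{\mathrm d}
\newcommand{\rmD}{\mathrm D}
\newcommand{\e}{\mathrm e}
\newcommand{\sfd}{\mathsf d}
\newcommand{\sfP}{\mathsf P}
\newcommand{\sfS}{\mathsf S}
\newcommand{\sfv}{\mathsf v}
\newcommand{\cL}{\mathcal L}
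\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\RCD}{\mathsf{RCD}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Contractivity and linearity of the heat flow]{Contractivity of transport distances\\ forces the heat flow to be linear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The heat flow of a metric measure space is in general nonlinear. We prove that it is linear as soon as it is Lipschitz for a Wasserstein distance of finite order, with a constant that stays bounded along a sequence of times tending to zero. The Bakry--\'Emery gradient estimate has the same consequence. No assumption on curvature, dimension, doubling or smoothness is made, and the distance may be extended.

It follows that, among spaces with the Sobolev-to-Lipschitz property, Wasserstein contractivity and gradient contractivity each characterize the $\RCD(K,\infty)$ condition, without assuming infinitesimal Hilbertianity. The proof combines a blow-up theorem for arbitrary Cheeger energies with a multiscale instability of nonlinear heat flows on flat tori.
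\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a complete Riemannian manifold the bound $\mathrm{Ric}\ge K$ is equivalent to either of the following properties of the heat flow $\sfP_t$, see \cite{vRS}:
\begin{align}
W_2(\sfP_t\rho,\sfP_t\sigma)&\le \e^{-Kt}\,W_2(\rho,\sigma),\label{eq:introW}\\
|\rmD\sfP_tf|^2&\le \e^{-2Kt}\,\sfP_t\big(|\rmD f|^2\big).\label{eq:introG}
\end{align}
Both make sense in any metric measure space $(X,\sfd,\m)$. There $\sfP_t$ is the gradient flow of the Cheeger energy $\Ch$, and it is linear exactly when $\Ch$ is a quadratic form. For quadratic $\Ch$, Ambrosio, Gigli and Savar\'e \cite{AGS15} proved that \eqref{eq:introW} and \eqref{eq:introG} characterize $\RCD(K,\infty)$ spaces, under a natural compatibility between the energy and the distance. Ambrosio, Erbar and Savar\'e \cite{AES} carried the theory over to extended spaces, such as the Wiener space; for recent work in that framework see \cite{GSV,SY}.

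In these characterizations quadraticity is a hypothesis. It is known to follow from the Evolution Variational Inequality for the entropy \cite{AGS14b}, which is a stronger requirement than \eqref{eq:introW}. In \cite[Rem.~10.10]{AES} the expectation is expressed that gradient contractivity too can hold only for quadratic energies. The evidence is a theorem of Ohta and Sturm \cite{OS}: in $\R^n$ with a smooth and strongly convex norm, \eqref{eq:introW} holds for some $K$ only if the norm is Euclidean. To our knowledge the question has remained open for general spaces. Even in normed spaces, \cite{OS} does not exclude the weaker estimate
\begin{equation}\label{eq:introC}
W_2(\sfP_t\rho,\sfP_t\sigma)\le C\,\e^{-Kt}\,W_2(\rho,\sigma),
\end{equation}
which is the usual substitute for \eqref{eq:introW} in sub-Riemannian geometry \cite{Kuwada,Stefani}.

We settle both questions. Our main result, Theorem~\ref{thm:main}, states that $\Ch$ is quadratic whenever there are $p<\infty$, $C_0<\infty$ and times $t_j\downarrow0$ such that
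\[
W_1(\sfP_{t_j}\rho,\sfP_{t_j}\sigma)\le C_0\,W_p(\rho,\sigma)
\]
for all bounded probability densities $\rho,\sigma$. The same conclusion follows from a Lipschitz estimate for the dynamic distances of \cite{AES}, and from \eqref{eq:introG} with any finite exponent $q\ge1$ in place of $2$. The space is arbitrary, and may be extended and infinite-dimensional. Thus linearity can be removed from the hypotheses of the contraction characterizations of $\RCD(K,\infty)$ (Corollary~\ref{cor:rcd}). Moreover \eqref{eq:introC} fails, for every $C$ and $K$, in every space whose Cheeger energy is not quadratic, however close to a Riemannian one it may be.

The mechanism is that a nonlinear heat flow moves the centre of mass. While a fast oscillation dies out, it displaces mass in a definite direction, by an amount comparable to the transport distance needed to create it. Superpose $n$ oscillations of very different frequencies. Creating them takes a distance $o(n)$, because they are almost orthogonal, whereas their $n$ displacements add up.

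The paper is organized as follows. Section~\ref{sec:prel} fixes the setting and recalls the facts we need about gradient flows.

A general space need not have tangent cones on which to run the above argument, and Section~\ref{sec:blow} provides a replacement. Given a Lipschitz map $u:X\to\R^2$, we show that the heat flow of $\psi(ku)$ at time $t/k^2$, with $\psi$ periodic, is described as $k\to\infty$ by the heat flows of flat two-dimensional tori, one for almost every point of $X$ (Theorem~\ref{thm:blow}). The idea comes from two-scale convergence \cite{Allaire} and from the use of oscillating test functions for Dirichlet forms \cite{Mosco}. The proof needs only locality and lower semicontinuity of the energy.

In Section~\ref{sec:transfer} we show that these tori inherit the transport and gradient estimates of $X$. Section~\ref{sec:tori} proves that their norms must then be Euclidean. Since these norms need be neither smooth nor strictly convex, corners are treated separately, by means of the total variation flow.

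Section~\ref{sec:main} contains the main theorem and its consequences, and Section~\ref{sec:ex} gives examples. The last one marks a limit of this rigidity: contractivity excludes non-Euclidean norms, but it does not exclude branching geodesics.

Our argument does not cover the distance $W_\infty$. In spaces without dilations, it does not cover a Lipschitz estimate assumed at a single time either.

\section{Preliminaries}\label{sec:prel}

\subsection{Spaces, Cheeger energy and transport distances}
We work in either of two settings.
\begin{itemize}
\item[(I)] $(X,\tau,\sfd,\m)$ is an extended metric measure space \cite[Def.~4.7]{AES}. Thus $\m$ is a Radon probability measure, the extended distance $\sfd$ is the supremum of a directed family of bounded $\tau$-continuous semidistances $\sfd_i$, and the Hausdorff topology $\tau$ is generated by the algebra $\cL$ of bounded, $\sfd$-Lipschitz, $\tau$-continuous functions.
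\item[(II)] $(X,\sfd)$ is a complete separable metric space, and $\m$ is a Borel measure with $\m(B_r(x_0))\le a\,\e^{ar^2}$ for some $a>0$, $x_0\in X$ and all $r$. Here $\cL$ is the algebra of Lipschitz functions with bounded support, and $\sfd_i:=\sfd$.
\end{itemize}
The Cheeger energy is the $L^2(X,\m)$-relaxation of $f\mapsto\int\Lip_a(f)^2\dd\m$ on $\cL$, where $\Lip_a$ is the asymptotic Lipschitz constant (with the upper integral in case (I)). On its domain $\V$ it has the form $\Ch(f)=\int|\rmD f|^2\dd\m$, where $|\rmD f|$ is the minimal relaxed slope. We use the following standard facts, see \cite[Sec.~4]{AGS14a} and \cite[Sec.~6]{AES}.
\begin{itemize}
\item[(a)] The map $f\mapsto|\rmD f|$ is subadditive and absolutely homogeneous $\m$-a.e., and $|\rmD f|=0$ $\m$-a.e.\ on each level set of $f$.
\item[(b)] If $f\in\cL$, then $|\rmD f|$ is bounded by any measurable majorant of $\Lip_a(f)$. The algebra $\cL$ is dense in $L^2$. Each $f\in\V$ is an $L^2$-limit of functions $f_n\in\cL$ such that suitable majorants of $\Lip_a(f_n)$ converge to $|\rmD f|$ in $L^2$.
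\item[(c)] The convex set $\{(f,G):f\in\V,\ |\rmD f|\le G\}$ is closed in $L^2\times L^2$.
\end{itemize}
By (b), $\V$ is stable under multiplication by bounded continuous Lipschitz functions. By (c), if $f_n\to f$ in $L^2$ and $\Ch(f_n)\to\Ch(f)<\infty$, then $|\rmD f_n|\to|\rmD f|$ in $L^2$. In particular, if $f\in\V$ depends measurably on a parameter as an element of $L^2$, so does $|\rmD f|$.

The heat flow $\sfP_t$ is the $L^2$ gradient flow of $\frac12\Ch$. It is an $L^2$-contraction, satisfies the maximum principle, preserves mass and commutes with multiplication by real constants. In case (I) it also commutes with the addition of constants.

Let $\cD$ be the set of bounded probability densities, with bounded support in case (II). We identify $\rho$ with $\rho\,\m$ and denote by $W_p$ the Wasserstein distance of order $p$. In case (I), $W_{\Ch}^2(\rho_0,\rho_1)$ is the infimum of $\int_0^1c(r)^2\dd r$ among the curves of probability densities such that
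\[
\Big|\int\zeta(\rho_t-\rho_s)\dd\m\Big|\le\int_s^tc(r)\Big(\int|\rmD\zeta|^2\rho_r\dd\m\Big)^{1/2}\dd r
\]
whenever $s<t$ and $\zeta,|\rmD\zeta|\in L^\infty$. The dual distance $W_{\Ch,*}$ of \cite[Def.~7.6]{AES} satisfies $W_2\le W_{\Ch,*}\le W_{\Ch}$ \cite[Prop.~7.9]{AES}.

\subsection{Convergence of gradient flows}
Let $E_n,E$ be convex, lower semicontinuous functionals with dense domain in a Hilbert space. Recall that $E_n\to E$ in the sense of Mosco if $\liminf_nE_n(v_n)\ge E(v)$ whenever $v_n\rightharpoonup v$, and every $v$ is the strong limit of a sequence with $E_n(v_n)\to E(v)$. In this case the resolvents and the gradient flows of $E_n$ converge strongly to those of $E$, for every convergent sequence of data. A decreasing sequence $(E_n)$ converges in the sense of Mosco to the lower semicontinuous envelope of $\inf_nE_n$, if this is proper. We refer to \cite[Ch.~3]{Attouch} and \cite[Ch.~III--IV]{Brezis}.

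\subsection{Heat flows on flat tori}
Let $\T=(\R/2\pi\Z)^2$, with its normalized Lebesgue measure $\rmd\theta$, and let $\kappa_j\ge0$ be the Fej\'er kernels. For a convex $H:\R^2\to[0,\infty)$ of at most quadratic growth we set
\[
E_H(\psi):=\sup_j\int_\T H(\nabla\kappa_j*\psi)\dd\theta,\qquad\psi\in L^2(\T).
\]
This functional is convex and lower semicontinuous. By Jensen's inequality the supremum is a limit, and it equals $\int H(\nabla\psi)\dd\theta$ for $\psi\in H^1(\T)$.

\begin{lemma}[Stability]\label{lem:stab}
If $H_n\to H$ locally uniformly, then $E_{H_n}\to E_H$ in the sense of Mosco.
\end{lemma}
\begin{proof}
If $\psi_n\rightharpoonup\psi$, then $\kappa_j*\psi_n\to\kappa_j*\psi$ in $C^1$ for each $j$, which gives the lower bound. A recovery sequence is $\kappa_{j(n)}*\psi$, with $j(n)\to\infty$ slowly.
\end{proof}

Given a seminorm $N$ on $\R^2$ and $\xi\in\R^2$, we write $E_{N,\xi}$ for the functional associated with $H=\frac12N(\xi+\cdot)^2$, and $\sfS^{N,\xi}_t$ for its gradient flow. We put $\sfS^N_t:=\sfS^{N,0}_t$. This flow commutes with translations and with affine maps $\psi\mapsto a\psi+b$. It preserves order, and therefore does not increase Lipschitz constants. Finally, we set
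\[
\|h\|_{-1,p}:=\inf\big\{\|Z\|_{L^p(\T;\R^2)}:\ \dive Z=h\big\}.
\]
If $h$ has zero mean, the field $Y=\nabla\Delta^{-1}h$ (with the Euclidean Laplacian) has zero mean and is the convolution of $h$ with an integrable kernel. Hence
\begin{equation}\label{eq:Y}
\|h\|_{-1,p}\le\|Y\|_p\le C\|h\|_p,\qquad1\le p\le\infty.
\end{equation}

\section{A blow-up theorem for Cheeger energies}\label{sec:blow}

For $v=(v_1,\dots,v_n)\in\V^n$, the values $|\rmD(\xi\cdot v)|(x)$, $\xi\in\mathbb Q^n$, extend for $\m$-a.e.\ $x$ to a seminorm $N^v_x$ on $\R^n$. For a measurable $a:X\to\R^n$ we write
\[
|a\cdot\rmd v|(x):=N_x^v(a(x)).
\]
This is the pointwise norm of Gigli's cotangent module \cite{Gigli}. The next two lemmas are variants of its chain rule and of the closure of its differential; we prove them in order to cover case (I).

\begin{lemma}[Chain rule]\label{lem:chain}
If $\Theta\in C^1(\R^n)$ and $\Theta(v)\in\V$, then $|\rmd\Theta(v)-\nabla\Theta(v)\cdot\rmd v|=0$ $\m$-a.e.
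\end{lemma}
\begin{proof}
By (b), $|\rmD\Xi(v)|\le\Lip(\Xi)\sum_i|\rmD v_i|$ for every Lipschitz $\Xi$ with $\Xi(0)=0$. Cover $\R^n$ by countably many cubes on which $\nabla\Theta$ oscillates by less than $\eps$. If $Q$ is one of them and $z\in Q$, then on $\{v\in Q\}$ the function $\Theta(v)-\nabla\Theta(z)\cdot v$ differs by a constant from some $\Xi(v)$ with $\Lip(\Xi)\le\eps$. By (a), the quantity in the statement is at most $2\eps\sum_i|\rmD v_i|$.
\end{proof}

From now on we fix $u=(u_1,u_2)\in\cL^2$ and write $N_x:=N^u_x$, so that $N_x(\xi)\le\Lip(u)|\xi|$. Let $X_0:=X$ in case (I) and $X_0:=\supp u$ in case (II). Then $\m(X_0)<\infty$ and $N_x=0$ outside $X_0$. We also fix $\chi\in\cL$ with $0\le\chi\le1$ and $\chi=1$ on $X_0$. The parameter $k$ runs through any sequence of positive reals tending to infinity.

\begin{lemma}[Closure]\label{lem:closure}
Let $f_k\in\V$ with $f_k\to0$ in $L^2$, let $a_k\rightharpoonup a$ in $L^2(X_0;\R^2)$ and let $G_k\rightharpoonup G$ in $L^2$. If $|a_k\cdot\rmd u+\rmd f_k|\le G_k$, then $N_x(a(x))\le G(x)$ for $\m$-a.e.\ $x\in X_0$.
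\end{lemma}
\begin{proof}
By Mazur's lemma we may assume that all convergences are strong. For $\xi\in\mathbb Q^2$ we have $|\rmD(\xi\cdot u+f_k)|\le G_k+N_x(\xi-a_k)$, so that (c) gives $N_x(\xi)\le G+N_x(\xi-a)$ $\m$-a.e. Now let $\xi\to a(x)$.
\end{proof}

\begin{lemma}[Approximate integration by parts]\label{lem:ibp}
Let $A\subset X_0$ be a measurable set on which $N_x\ge\lambda|\cdot|$, with $\lambda>0$. Let $Z\in C^\infty(\T;\R^2)$ and $\theta\in\T$. If $\zeta_k\in\V$, and both $\zeta_k$ and $k^{-1}|\rmD\zeta_k|$ are bounded in $L^2$, then
\begin{equation}\label{eq:ibp}
\Big|\int_A\zeta_k\,(\dive Z)(\theta+ku)\dd\m\Big|\le\frac2{\lambda k}\int_A|Z|(\theta+ku)\,|\rmD\zeta_k|\dd\m+o(1).
\end{equation}
In particular, for every $\psi\in C(\T)$,
\begin{equation}\label{eq:equi}
\lim_{k\to\infty}\int_A\psi(\theta+ku)\dd\m=\m(A)\int_\T\psi .
\end{equation}
\end{lemma}
\begin{proof}
Fix $i\in\{1,2\}$ and put $f_k=-k^{-1}\zeta_kZ_i(\theta+ku)$ and $a_k=\zeta_k\nabla Z_i(\theta+ku)$. The chain rule gives
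\[
|a_k\cdot\rmd u+\rmd f_k|=k^{-1}|Z_i|(\theta+ku)\,|\rmD\zeta_k|=:G_k .
\]
Along any subsequence on which $a_k\rightharpoonup a$ and $G_k\rightharpoonup G$, Lemma~\ref{lem:closure} yields $\lambda|a|\le G$ on $A$. Integrating the $i$-th component of $a$ over $A$ and summing over $i$ we obtain \eqref{eq:ibp}. The choice $\zeta_k=\chi$ gives \eqref{eq:equi} for smooth $\psi$ with zero mean, and the general case follows by uniform approximation.
\end{proof}

On $\cH:=L^2(X\times\T)$ consider the unitary operators
\[
U_kF(x,\theta):=F(x,\theta+ku(x)).
\]
Fix $\xi\in\R^2$. For $F\in\cH$ we set $f_{k,\theta}:=\xi\cdot u+k^{-1}U_kF(\cdot,\theta)$ and
\[
\cC_k(F):=\frac12\int_\T\Ch(f_{k,\theta})\dd\theta,\qquad
\cC(F):=\int_XE_{N_x,\xi}(F(x,\cdot))\dd\m(x).
\]
If $\cC_k(F)<\infty$, we define $g_k[F]\in\cH$ by $U_kg_k[F](\cdot,\theta)=|\rmD f_{k,\theta}|$. Then $\cC_k(F)=\frac12\|g_k[F]\|_\cH^2$.

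Both functionals are convex and lower semicontinuous. They are integrals, so their resolvents, and hence their gradient flows, are computed fibre by fibre. The flow of $\cC_k$ is
\begin{equation}\label{eq:Sk}
\sfS^{k,\xi}_tF=k\,U_k^{-1}\big(\sfP_{t/k^2}f_{k,\theta}-\xi\cdot u\big),\qquad\text{and}\qquad\sfS^{k,0}_t=U_k^{-1}\sfP_{t/k^2}U_k .
\end{equation}
The flow of $\cC$ is $x\mapsto\sfS^{N_x,\xi}_tF(x,\cdot)$, which is measurable by Lemma~\ref{lem:stab}. Gradients and convolutions of elements of $\cH$ always refer to the variable $\theta$.

Call $F$ \emph{elementary} if it is a finite sum $\sum_nF_n(x)e_n(\theta)$, where $F_n\in\V$ and the $e_n$ are real trigonometric monomials. For such $F$, the chain rule and Fubini's theorem give
\begin{equation}\label{eq:gk}
g_k[F](\cdot,\theta)=\Big|\big(\xi+\nabla F(\cdot,\theta)\big)\cdot\rmd u+\frac1k\sum_ne_n(\theta)\,\rmd F_n\Big| .
\end{equation}

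\begin{theorem}[Blow-up]\label{thm:blow}\
\begin{itemize}
\item[(i)] If $F_k\rightharpoonup F$ and $g_k[F_k]\rightharpoonup g$ in $\cH$, then $N_x(\xi+\nabla\kappa_j*F)\le\kappa_j*g$ a.e., for every $j$.
\item[(ii)] $\cC_k\to\cC$ in the sense of Mosco. In particular, if $F_k\to F$ in $\cH$, then $\sfS^{k,\xi}_tF_k$ converges in $\cH$ to $x\mapsto\sfS^{N_x,\xi}_tF(x,\cdot)$, for every $t\ge0$.
\end{itemize}
\end{theorem}
\begin{proof}
(i) Put $\tilde F_k=\kappa_j*F_k$. Convolution commutes with $U_k$, so (c) and Jensen's inequality give
\begin{equation}\label{eq:jensen}
g_k[\tilde F_k]\le\kappa_j*g_k[F_k].
\end{equation}
The function $U_k\tilde F_k$ is a trigonometric polynomial in $\theta$ with values in $\V$, so its coefficients belong to $\V$. Those of $\tilde F_k$ are combinations of these with factors $\cos(kn\cdot u)$ and $\sin(kn\cdot u)$, $n\in\Z^2$. Hence $\tilde F_k$ is elementary.

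By \eqref{eq:gk}, both sides of \eqref{eq:jensen} are continuous in $\theta$ for $\m$-a.e.\ $x$. For each fixed $\theta$ we may therefore apply Lemma~\ref{lem:closure} with
\[
f_k=k^{-1}\tilde F_k(\cdot,\theta),\qquad a_k=\xi+\nabla\tilde F_k(\cdot,\theta),\qquad G_k=\kappa_j*g_k[F_k](\cdot,\theta).
\]
This proves (i).

(ii) Let $F_k\rightharpoonup F$ with $\liminf_k\cC_k(F_k)<\infty$. Pass to a subsequence that realizes the lower limit and along which $g_k[F_k]\rightharpoonup g$. By (i) and Fatou's lemma in $j$,
\[
\cC(F)\le\tfrac12\|g\|^2_\cH\le\liminf_k\cC_k(F_k).
\]
If $F$ is elementary, \eqref{eq:gk} shows that $\cC_k(F)\to\cC(F)$. An arbitrary $F$ is approximated in $\cH$ and in the energy $\cC$ by $\kappa_j*F$, and this in turn by elementary functions, since $\V$ is dense in $L^2$. A diagonal argument gives a recovery sequence.
\end{proof}

\section{From metric measure spaces to flat tori}\label{sec:transfer}

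We consider three hypotheses. In each of them $t_j\downarrow0$ is some sequence of times, $C_0<\infty$, and $p,q\in[1,\infty)$. The second is formulated in case (I) only.
\begin{align}
&W_1(\sfP_{t_j}\rho,\sfP_{t_j}\sigma)\le C_0\,W_p(\rho,\sigma)&&\text{for all }\rho,\sigma\in\cD;\tag{$\mathsf L_p$}\label{Lp}\\
&W_2(\sfP_{t_j}\rho,\sfP_{t_j}\sigma)\le C_0\,W_{\Ch}(\rho,\sigma)&&\text{for all }\rho,\sigma\in\cD;\tag{$\mathsf L_{\Ch}$}\label{LCh}\\
&|\rmD\sfP_{t_j}f|^q\le c_j\,\sfP_{t_j}\big(|\rmD f|^q\big)&&\text{for all }f\in\cL,\text{ where }c_j\to1.\tag{$\mathsf G_q$}\label{Gq}
\end{align}

\begin{definition}[Blow-up norms]
A norm $N$ on $\R^2$ is a blow-up norm of $u$ if for every $\eps>0$ the set
\[
A_\eps:=\big\{x\in X_0:\ |N_x(\xi)-N(\xi)|\le\eps|\xi|\ \text{ for all }\xi\in\R^2\big\}
\]
has positive measure.
\end{definition}

Throughout this section $N$ is such a norm and $\lambda>0$ satisfies $N\ge2\lambda|\cdot|$. We write $A=A_\eps$ with $\eps\le\lambda$, so that Lemma~\ref{lem:ibp} applies, and $\m_A:=\m|_A/\m(A)$. We will show that the transport hypotheses imply the following property of $N$: there is $C<\infty$ such that
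\begin{equation}\tag{$\mathsf T_p$}\label{Tp}
\Big|\int_\T\Phi\,(\sfS^N_tf-\sfS^N_tg)\dd\theta\Big|\le C\,\|\nabla\Phi\|_\infty\,\|f-g\|_{-1,p}
\end{equation}
for all $t\ge0$, $\Phi\in C^\infty(\T)$ and $f,g\in L^2(\T)$ with the same mean.

By convolution and affine invariance, it suffices to consider smooth $f,g:\T\to[\frac12,2]$ with mean $1$, and $f-g=\dive Z$ with $Z$ smooth. For such data it is enough to prove that
\begin{equation}\label{eq:goal}
\Big|\int\!\!\int_\T\Phi\,(\sfS^{N_x}_tf-\sfS^{N_x}_tg)\dd\theta\dd\m_A(x)\Big|\le C\,\|\nabla\Phi\|_\infty\|Z\|_p
\end{equation}
with $C$ depending only on $C_0$, $p$, $\lambda$ and $\Lip(u)$. Indeed, Lemma~\ref{lem:stab} then allows us to let $\eps\downarrow0$. We fix such $f,g,Z$ and $t>0$, and we let $k$ run through the sequence $\sqrt{t/t_j}$.

\subsection{Static transport distances}
The relaxed slope is adapted to the exponent $2$. To reach every $p$ we truncate the cost, which amounts to allowing a small error in total variation.

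\begin{lemma}[Transport at scale $1/k$]\label{lem:cost}
Let $p\in[2,\infty)$, $\theta\in\T$ and $M>0$. Let $\rho_k,\sigma_k\in\cD$ be proportional to $1_Af(\theta+ku)$ and $1_Ag(\theta+ku)$. The optimal transport cost $\gamma_k$ between them for the cost function $(k\sfd)^p\wedge M$ satisfies
\[
\limsup_{k\to\infty}\gamma_k\le C(p,\lambda)\,\|Z\|_p^p .
\]
\end{lemma}
\begin{proof}
The number $\gamma_k$ is the supremum of the optimal costs for $(k\sfd_i)^p\wedge M$, and Kantorovich duality applies to these \cite[Thm.~5.1, Prop.~2.3]{AES}. So there are an index $i$ and bounded measurable functions $\alpha_0,\beta$ such that, with $D:=k\sfd_i$,
\[
\alpha_0(x)-\beta(y)\le D(x,y)^p\wedge M,\qquad\gamma_k\le\int(\alpha_0\sigma_k-\beta\rho_k)\dd\m+\frac1k .
\]
Normalize $\inf\beta=0$. Then $\alpha_0\le M$, so we may replace $\beta$ by $\beta\wedge M$. Define
\[
\alpha(x):=\inf_y\big(\beta(y)+D(x,y)^p\big),\qquad\zeta(x):=\inf_y\big(\beta(y)+2D(x,y)^p\big),\qquad w:=\zeta-\alpha .
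\]
We have $\alpha_0\le\alpha$ and $0\le\alpha\le\zeta\le\beta\le M$. Both $\alpha$ and $\zeta$ are $D$-Lipschitz, with a constant depending only on $M$ and $p$.

If $y$ is $\delta$-optimal for $\zeta(x)$, then $D(x,y)^p\le w(x)+\delta$. Consequently
\[
\zeta(x')-\zeta(x)\le2p\big(w(x)^{1/p}+D(x,x')\big)^{p-1}D(x,x')\qquad\text{for all }x,x',
\]
and since $w$ is continuous, $\Lip_a(\zeta)\le2pk\,w^{1-1/p}$.

By \eqref{eq:equi} the normalizing factors of $\rho_k$ and $\sigma_k$ tend to $1/\m(A)$. Applying \eqref{eq:ibp} to $\chi\zeta$ we get
\begin{align*}
\gamma_k&\le\int\zeta(\sigma_k-\rho_k)\dd\m-\int w\,\sigma_k\dd\m+o(1)\\
&\le\int\Big(\frac{4p}\lambda|Z|(\theta+ku)\,w^{1-1/p}-\frac w4\Big)\dd\m_A+o(1).
\end{align*}
By Young's inequality the integrand is at most $C(p,\lambda)|Z|^p(\theta+ku)$. We conclude by \eqref{eq:equi}.
\end{proof}

\begin{proposition}\label{prop:static}
If \eqref{Lp} holds with $p\in[2,\infty)$, then $N$ satisfies \eqref{Tp}.
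\end{proposition}
\begin{proof}
Let $\phi_k:=\chi\,\Phi(\theta+ku)$. These functions are bounded in $L^2$, and $\Lip(\phi_k)\le k\Lip(u)\|\nabla\Phi\|_\infty+O(1)$. Put
\[
a_k(\theta):=\frac1{\m(A)}\int\phi_k\,\Big(\sfP_{t/k^2}\big(1_Af(\theta+ku)\big)-\sfP_{t/k^2}\big(1_Ag(\theta+ku)\big)\Big)\dd\m .
\]
The $a_k$ are uniformly bounded. By \eqref{eq:Sk} and Theorem~\ref{thm:blow}, $\int_\T a_k\dd\theta$ converges to the double integral in \eqref{eq:goal}. By Fatou's lemma it remains to bound $\limsup_k|a_k(\theta)|$ for each fixed $\theta$.

Take an optimal plan in Lemma~\ref{lem:cost}, and modify it by leaving in place the mass that it moves between points with $(k\sfd)^p\ge M$. This mass is at most $\gamma_k/M$. The new plan joins $\rho_k$ to a density $\sigma_k'\in\cD$ such that
\[
\sigma_k'\le\rho_k+\sigma_k,\qquad\|\sigma_k'-\sigma_k\|_1\le2\gamma_k/M,\qquad k\,W_p(\rho_k,\sigma_k')\le\gamma_k^{1/p}.
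\]
We use \eqref{Lp} for the pair $\rho_k,\sigma_k'$, and the $L^2$-contractivity of $\sfP$ for the remaining differences:
\[
|a_k(\theta)|\le C_0\,k^{-1}\Lip(\phi_k)\,\gamma_k^{1/p}+\|\phi_k\|_2\,\|\sigma_k'-\sigma_k\|_2+o(1).
\]
The densities are bounded independently of $k$ and $M$, so the upper limit of the second term is $O(M^{-1/2})$. Letting $k\to\infty$ and then $M\to\infty$ proves \eqref{eq:goal}.
\end{proof}

\subsection{Dynamic transport distances}

\begin{proposition}\label{prop:dynamic}
In case (I), if \eqref{LCh} holds, then $N$ satisfies \eqref{Tp} with $p=2$.
\end{proposition}
\begin{proof}
Let $v,h\in L^\infty(X)$, and suppose that $|\int h\zeta\dd\m|\le a\Ch(\zeta)^{1/2}$ for all $\zeta\in\V$. In particular $h$ has zero mean. For small $s>0$ the densities $\rho=1+s(v-\int v\dd\m)$ and $\rho+sh$ take values in $[\frac12,2]$. Linear interpolation gives $W_{\Ch}(\rho,\rho+sh)\le\sqrt2\,sa$. If $\phi\in\cL$ and $|\phi(x)-\phi(y)|\le\ell(x)\sfd(x,y)$ with $\ell>0$ measurable, then \eqref{LCh} and the Cauchy--Schwarz inequality along an optimal plan yield
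\begin{equation}\label{eq:lin}
\Big|\int\phi\,\big(\sfP_{t_j}(v+h)-\sfP_{t_j}v\big)\dd\m\Big|\le2C_0\,a\,\|\ell\|_2 .
\end{equation}

Take $\xi=0$, $F:=1_A(f-g)$ and $G:=1_Ag$. For $\delta>0$ let $\Xi_k$ minimize
\[
\Xi\mapsto\cC_k(\Xi)+\tfrac\delta2\|\Xi\|_\cH^2-\langle F,\Xi\rangle,
\]
and let $\Xi$ be the corresponding minimizer for $\cC$. By Theorem~\ref{thm:blow}, $\Xi_k\to\Xi$ in $\cH$. By homogeneity, $2\cC_k(\Xi_k)+\delta\|\Xi_k\|^2=\langle F,\Xi_k\rangle$, and likewise for $\Xi$. An integration by parts on $\T$ gives
\[
\langle F,\Xi\rangle\le\lambda^{-1}\m(A)^{1/2}\|Z\|_2\,(2\cC(\Xi))^{1/2}.
\]
Therefore
\begin{equation}\label{eq:res}
\lim_k2\cC_k(\Xi_k)+\delta\|\Xi\|^2\le\lambda^{-2}\,\m(A)\,\|Z\|_2^2 .
\end{equation}

For a.e.\ $\theta$, the function $h=U_k(F-\delta\Xi_k)(\cdot,\theta)$ is a subgradient of $\frac1{2k^2}\Ch$ at $U_k\Xi_k(\cdot,\theta)$. It is bounded, by the maximum principle for the resolvent. It is thus admissible in \eqref{eq:lin}, with $a=k^{-2}\Ch(U_k\Xi_k(\cdot,\theta))^{1/2}$. We choose $v=U_kG(\cdot,\theta)$ and $\phi=\eta\,\Phi(\theta+ku)$ with $\eta\in\cL$, so that $\ell=k\Lip(u)\|\nabla\Phi\|_\infty|\eta|+O(1)$. Integrating \eqref{eq:lin} in $\theta$ we find
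\[
\big|\big\langle\eta\Phi,\ \sfS^{k,0}_t(G+F-\delta\Xi_k)-\sfS^{k,0}_tG\big\rangle\big|\le2C_0\big(\Lip(u)\|\nabla\Phi\|_\infty\|\eta\|_2+o(1)\big)\big(2\cC_k(\Xi_k)\big)^{1/2}.
\]
Let $k\to\infty$. Then let $\delta\downarrow0$, noting that $\delta\Xi\to0$ by \eqref{eq:res}. Finally let $\eta\to1_A$ in $L^2$ and divide by $\m(A)$. This gives \eqref{eq:goal}.
\end{proof}

\subsection{Gradient estimates}

\begin{proposition}\label{prop:grad}
If \eqref{Gq} holds, then for all $\xi\in\R^2$, all $t>0$ and all trigonometric polynomials $\psi$,
\begin{equation}\label{eq:gradT}
N\big(\xi+\nabla\sfS^{N,\xi}_t\psi\big)^q\le\sfS^N_t\big(N(\xi+\nabla\psi)^q\big)\qquad\text{a.e.\ in }\T .
\end{equation}
\end{proposition}
\begin{proof}
Let $F=\chi\psi$, so that $f_{k,\theta}\in\cL$, and let $F_k=\sfS^{k,\xi}_tF$. By \eqref{eq:Sk}, the hypothesis applied to $f_{k,\theta}$ reads
\[
g_k[F_k]^q\le c_j\,\sfS^{k,0}_t\big(g_k[F]^q\big).
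\]
By \eqref{eq:gk}, $g_k[F]^q\to N_x(\xi+\nabla\psi)^q$ in $\cH$. Hence the right-hand side converges in $\cH$ to $R(x,\cdot):=\sfS^{N_x}_t(N_x(\xi+\nabla\psi)^q)$. Since $\cC_k(F_k)\le\cC_k(F)$, a subsequence of $g_k[F_k]$ has a weak limit $g$, and $g\le R^{1/q}$.

Theorem~\ref{thm:blow}(i), in the limit of the Fej\'er kernels, now gives \eqref{eq:gradT} with $N_x$ in place of $N$, for $\m$-a.e.\ $x\in A$. Choose such points $x_n\in A_{1/n}$. By Lemma~\ref{lem:stab} the right-hand sides converge in $L^2(\T)$, and the gradients on the left converge weakly. The inequality passes to the limit by convexity.
\end{proof}

\section{Rigidity of heat flows on flat tori}\label{sec:tori}

In this section $N$ is an arbitrary norm on $\R^2$, $H:=\frac12N^2$, $\sfS:=\sfS^N$ and $p\in[2,\infty)$.

\subsection{Norms with a corner}
If $H$ is not differentiable at $\xi$, then $\xi\ne0$ and $\partial H(\xi)$ is a segment in the line $\{b:b\cdot\xi=N(\xi)^2\}$. Choose the basis formed by $\xi/N(\xi)$ and a suitably scaled vector orthogonal to the midpoint of this segment. In these coordinates
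\begin{equation}\label{eq:corner}
\partial H(1,0)=\{1\}\times[-1,1].
\end{equation}

\begin{proposition}\label{prop:corner}
If \eqref{eq:corner} holds, then \eqref{Tp} fails.
\end{proposition}
\begin{proof}
Write $\theta=(x,y)$ and $g=\cos x$. The semigroup $v\mapsto\eps^{-1}(\sfS_{\eps t}(g+\eps v)-g)$ is the gradient flow of
\[
v\mapsto\frac1\eps\int_\T\big(H(\nabla g+\eps\nabla v)-H(\nabla g)\big)\dd\theta .
\]
By \eqref{eq:corner}, $\partial H(a,0)=\{a\}\times[-|a|,|a|]$. So, as $\eps\downarrow0$, these functionals decrease on $H^1(\T)$ to
\[
\int_\T\big(v\cos x+|\sin x|\,|\partial_yv|\big)\dd\theta .
\]
The lower semicontinuous envelope has the total variation in $y$ in place of $\int|\partial_yv|\dd y$. Its gradient flow, started at $v=v(y)$, is $-t\cos x+\mathsf V_{t|\sin x|}v$, where $\mathsf V$ is the total variation flow on the circle. Applying \eqref{Tp} to $g+\eps v$ and $g$ and letting $\eps\downarrow0$, we would get
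\begin{equation}\label{eq:TV}
\Big|\int_\T\Phi\;\mathsf V_{t|\sin x|}v\dd\theta\Big|\le C\,\|\nabla\Phi\|_\infty\|v\|_{-1,p}.
\end{equation}

For small $\ell>0$, divide the circle into consecutive arcs of lengths $\ell,\ell,\pi-2\ell,\ell,\ell,\pi-2\ell$. Let $v$ take on them the values
\[
1/\ell,\quad-1/\ell,\quad0,\quad-1/\ell,\quad1/\ell,\quad0 .
\]
It has a primitive bounded by $1$ and supported in the four short arcs, so $\|v\|_{-1,p}\le C\ell^{1/p}$.

The six arcs are alternately local maxima and local minima of $v$. Let $z$ be the function that is affine on each arc and equals the sign of the jump of $v$ at each endpoint. Then $\mathsf V_sv=v+sz'$ as long as no jump changes sign. This is the case for $s\le\frac14$ if $\ell$ is small. In particular, $\mathsf V_sv=2s/(\pi-2\ell)$ on the last arc.

Take $t=\frac14$ and a fixed nonzero $\Phi=\Phi(y)\ge0$ supported in that arc. The left-hand side of \eqref{eq:TV} stays bounded away from zero as $\ell\downarrow0$, a contradiction.
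\end{proof}

\subsection{Differentiable norms}
Assume now that $H\in C^1(\R^2)$. The map $J:=\nabla H$ is continuous and monotone, and $J(a\xi)=aJ(\xi)$ for $a\in\R$. The flow $\sfS$ solves $\partial_tf=\dive J(\nabla f)$.

If $(J(\xi)-J(\eta))\cdot(\xi-\eta)=0$, the tangent plane to $H$ at $\xi$ also touches its graph at $\eta$, so that $J(\xi)=J(\eta)$. By compactness and homogeneity, for every $\delta>0$ there is $C_\delta$ such that
\begin{equation}\label{eq:mono}
|J(\xi)-J(\eta)|^2\le\delta(|\xi|^2+|\eta|^2)+C_\delta\,(J(\xi)-J(\eta))\cdot(\xi-\eta).
\end{equation}

Let $\psi$ be Lipschitz on $\T$ with zero mean, and let $\Psi_s:=\sfS_s\psi$. The functions $\Psi_s$ are uniformly Lipschitz. By the Poincar\'e inequality and the monotonicity of the energy, they tend to zero exponentially in $H^1$. We can therefore define the \emph{drift} of $\psi$,
\[
\sfv(\psi):=\int_0^\infty\!\!\int_\T J(\nabla\Psi_s)\dd\theta\dd s\ \in\R^2 .
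\]
Let $\omega=\cos\theta_1$ or $\omega=\cos\theta_2$. For integers $k\ge2$ put
\[
o_k:=k\,\omega\,\psi(k\,\cdot),\qquad z:=\nabla\omega\cdot\sfv(\psi).
\]

We record an elementary estimate. If $\varphi\in L^p(\T)$ has zero mean and $Y=\nabla\Delta^{-1}\varphi$, then
\begin{equation}\label{eq:osc}
k\,\omega\,\varphi(k\,\cdot)=\dive\big(\omega\,Y(k\,\cdot)\big)-\nabla\omega\cdot Y(k\,\cdot),\qquad\|\omega\,\varphi(k\,\cdot)\|_{-1,p}\le\frac Ck\|\varphi\|_p .
\end{equation}
The bound follows from the identity and \eqref{eq:Y}, since $\nabla\omega\cdot Y(k\,\cdot)$ has zero mean. It also holds with a derivative of $\omega$ in place of $\omega$.

\begin{lemma}[An oscillation leaves its drift behind]\label{lem:step}
Let $h$ be Lipschitz on $\T$ and let $\delta>0$. There is $T>0$ such that, for all large $k$,
\[
\big\|\sfS_{T/k^2}(h+o_k)-(h+z)\big\|_{-1,p}\le\delta .
\]
\end{lemma}
\begin{proof}
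\textbf{Step 1: convergence of the fluxes.} Fix $T$, and for $s\in[0,T]$ set
\[
v_s=k^{-1}\sfS_{s/k^2}(h+o_k),\quad\tilde v_s=\omega\,\Psi_s(k\,\cdot),\quad P_s=k^{-1}\nabla v_s,\quad Q_s=\omega\,(\nabla\Psi_s)(k\,\cdot).
\]
All four are bounded uniformly in $k$ and $s$, because $\sfS$ increases neither the supremum norm nor the Lipschitz constant. By the homogeneity of $J$,
\[
\partial_sv_s=k^{-1}\dive J(P_s),\qquad\partial_s\tilde v_s=k^{-1}\dive J(Q_s)-k^{-1}\nabla\omega\cdot J(\nabla\Psi_s)(k\,\cdot).
\]
Moreover $v_0-\tilde v_0=h/k$ and $k^{-1}\nabla(v_s-\tilde v_s)=P_s-Q_s+O(1/k)$. Testing the difference of the two equations with $v_s-\tilde v_s$ gives
\[
\int_0^T\!\!\int_\T\big(J(P_s)-J(Q_s)\big)\cdot(P_s-Q_s)\dd\theta\dd s=O(1/k).
\]
By \eqref{eq:mono}, $J(P)-J(Q)\to0$ in $L^2((0,T)\times\T)$. Since it is uniformly bounded, it tends to zero in $L^p$ as well.

\textbf{Step 2: the state at time $T/k^2$.} Let $B_T:=\int_0^TJ(\nabla\Psi_s)\dd s$, so that $\dive B_T=\Psi_T-\psi$. We have
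\[
kv_T=h+o_k+\dive\int_0^TJ(P_s)\dd s .
\]
By Step 1, up to an error tending to zero in $\|\cdot\|_{-1,p}$, this equals
\[
h+o_k+\dive\big(\omega\,B_T(k\,\cdot)\big)=h+k\,\omega\,\Psi_T(k\,\cdot)+\nabla\omega\cdot B_T(k\,\cdot).
\]
Applying \eqref{eq:osc} to $\Psi_T$ and to the components of $B_T-\int B_T$, we obtain
\[
\limsup_{k\to\infty}\|kv_T-(h+z)\|_{-1,p}\le C\|\Psi_T\|_p+C\Big|\int_\T B_T\dd\theta-\sfv(\psi)\Big| .
\]
The right-hand side tends to zero as $T\to\infty$.
\end{proof}

\begin{proposition}\label{prop:smooth}
If $H\in C^1(\R^2)$ and \eqref{Tp} holds, then $N$ is Euclidean.
\end{proposition}
\begin{proof}
\textbf{Step 1: every drift vanishes.} Fix $\psi$ and $\omega$ as above, let $Y=\nabla\Delta^{-1}\psi$, and let $n$ be a positive integer. We choose inductively integers $k_1,\dots,k_n>n$ and times $s_1,\dots,s_n>0$, and we set
\[
f_j:=(n-j)z+\sum_{i=1}^jo_{k_i},\qquad Y_j:=\omega\,Y(k_j\,\cdot).
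\]
Note that $f_j=(f_{j-1}-z)+o_{k_j}$, and that $\omega\,Y(k\,\cdot)\rightharpoonup0$ in $L^2$ as $k\to\infty$. By Lemma~\ref{lem:step} with $h=f_{j-1}-z$, we can thus choose $k_j$ and $s_j$ so that
\begin{equation}\label{eq:choice}
\|\sfS_{s_j}f_j-f_{j-1}\|_{-1,p}\le\frac1n,\qquad|\langle Y_i,Y_j\rangle|\le\frac1n\quad\text{for }i<j .
\end{equation}

Below, $C$ is independent of $n$. We have $\|\sum_jY_j\|_2\le C\sqrt n$ and $\|\sum_jY_j\|_\infty\le Cn$. By \eqref{eq:osc}, $\|o_{k_j}-\dive Y_j\|_{-1,p}\le C/k_j\le C/n$. Interpolating, we find
\begin{equation}\label{eq:cheap}
\|f_n\|_{-1,p}\le C\,n^{1-1/p}.
\end{equation}

Let $T_j=s_1+\dots+s_j$ and $T_0=0$. Apply \eqref{Tp} at time $T_{j-1}$, with $\Phi=z$, to the pair $\sfS_{s_j}f_j$, $f_{j-1}$. By \eqref{eq:choice},
\[
\big|\langle z,\ \sfS_{T_j}f_j-\sfS_{T_{j-1}}f_{j-1}\rangle\big|\le C/n .
\]
Sum over $j$, and recall that $f_0=nz$. Then apply \eqref{Tp} to the pair $f_n$, $0$ and use \eqref{eq:cheap}:
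\[
n\|z\|_2^2\le C+\big|\langle z,\sfS_{T_n}f_n\rangle\big|\le C+C\,n^{1-1/p}.
\]
Since $n$ is arbitrary, $z=0$. The two choices of $\omega$ give $\sfv(\psi)=0$.

\textbf{Step 2: the mean flux vanishes.} For $t>0$,
\[
\int_0^t\!\!\int_\T J(\nabla\Psi_s)\dd\theta\dd s=\sfv(\psi)-\sfv(\Psi_t)=0 .
\]
On the other hand, testing the equation with $\Psi_s-\psi$ gives
\[
\frac1t\int_0^t\!\!\int_\T\big(J(\nabla\Psi_s)-J(\nabla\psi)\big)\cdot\nabla(\Psi_s-\psi)\le-\frac1t\int_0^t\!\!\int_\T J(\nabla\psi)\cdot\nabla(\Psi_s-\psi).
\]
The right-hand side tends to zero as $t\downarrow0$, since $\Psi_s\rightharpoonup\psi$ in $H^1$. By \eqref{eq:mono} we conclude that
\begin{equation}\label{eq:null}
\int_\T J(\nabla\psi)\dd\theta=0\qquad\text{for every Lipschitz }\psi .
\end{equation}

\textbf{Step 3: $J$ is linear.} This is the classical argument for null Lagrangians. Let $\xi_1,\xi_2$ be linearly independent and $\xi_3=-\xi_1-\xi_2$. For small $r>0$, the function $\psi=\min\{\max_i\xi_i\cdot\theta,\,r\}$ is constant outside a small triangle, so it defines a function on $\T$. Its gradient equals $\xi_i$ on three triangles, whose areas are equal because $\int\nabla\psi=0$. Hence \eqref{eq:null} reads $J(\xi_1)+J(\xi_2)=J(\xi_1+\xi_2)$. Together with homogeneity, this shows that $J$ is linear, so $H$ is quadratic.
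\end{proof}

\subsection{Gradient contractivity}

\begin{proposition}\label{prop:gradrigid}
If \eqref{eq:gradT} holds for all $\xi$, $t$ and all trigonometric polynomials $\psi$, then $N$ is Euclidean.
\end{proposition}
\begin{proof}
By Alexandrov's theorem and homogeneity, there is $\xi$ with $N(\xi)=1$ at which $H$ has an expansion
\[
H(\xi+\eta)=\tfrac12+b\cdot\eta+\tfrac12\,\mathsf Q\eta\cdot\eta+o(|\eta|^2).
\]
Here $b=\nabla N(\xi)\ne0$. Let $n\in\Z^2$ with $b\cdot n\ne0$, and let $\psi=\sin(n\cdot\theta)$.

The curve $v^\eps_t=\eps^{-1}\sfS^{N,\xi}_t(\eps\psi)$ is the gradient flow associated with the integrand $\eps^{-2}(H(\xi+\eps\eta)-\frac12-\eps\,b\cdot\eta)$. By Lemma~\ref{lem:stab}, $v_t^\eps\to\e^{-t\mathsf Qn\cdot n}\psi$ in $L^2$ as $\eps\downarrow0$. The convexity of $N^q$, the estimate \eqref{eq:gradT} and the affine invariance of $\sfS$ give
\[
b\cdot\nabla v^\eps_t\le\frac{N(\xi+\eps\nabla v_t^\eps)^q-1}{q\eps}\le\sfS_t\Big(\frac{N(\xi+\eps\nabla\psi)^q-1}{q\eps}\Big).
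\]
The argument of $\sfS_t$ converges uniformly to $(b\cdot n)\cos(n\cdot\theta)$.

If $a\in\partial H(n)$, then $a\cdot n=N(n)^2$, and $-\sin(n\cdot\theta)\,a$ is an admissible flux for $\cos(n\cdot\theta)$. Hence $\sfS_t\cos(n\cdot\theta)=\e^{-tN(n)^2}\cos(n\cdot\theta)$. Passing to the limit in the sense of distributions, we obtain
\[
\big(\e^{-tN(n)^2}-\e^{-t\mathsf Qn\cdot n}\big)\,(b\cdot n)\cos(n\cdot\theta)\ge0\qquad\text{on }\T .
\]
Since the cosine changes sign, $N(n)^2=\mathsf Qn\cdot n$. The admissible directions $n$ are dense, so $N^2$ is quadratic.
\end{proof}

\section{From contractivity to linearity, and consequences}\label{sec:main}

\begin{theorem}[Contractivity forces linearity]\label{thm:main}
Let $X$ be as in (I) or (II). Assume that one of the following holds:
\begin{itemize}
\item[(i)] \eqref{Lp}, for some $p\in[1,\infty)$;
\item[(ii)] \eqref{LCh}, in case (I);
\item[(iii)] \eqref{Gq}, for some $q\in[1,\infty)$.
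\end{itemize}
Then $\Ch$ is a quadratic form and the heat flow is linear.

In particular, if $\Ch$ is not quadratic, the Lipschitz constant of $\sfP_t$ on $\cD$ (possibly infinite) tends to infinity as $t\downarrow0$. This holds for each $W_p$ with $1\le p<\infty$, and in case (I) also for $W_{\Ch,*}$ and $W_{\Ch}$.
\end{theorem}
\begin{proof}
Suppose first that $\Ch$ satisfies the parallelogram identity on $\cL$. By (b) and lower semicontinuity,
\[
\Ch(f+g)+\Ch(f-g)\le2\Ch(f)+2\Ch(g)\qquad\text{for all }f,g\in\V .
\]
The same inequality for $f+g$ and $f-g$ is the reverse one, so $\Ch$ is quadratic.

Hence, if $\Ch$ is not quadratic, there is $u\in\cL^2$ such that $N_x$ violates the parallelogram identity on a set of positive measure. A seminorm on $\R^2$ with nontrivial kernel satisfies the identity, so these $N_x$ are norms. The space of seminorms is separable, and thus the essential range of $x\mapsto N_x$ contains one of them. In other words, $u$ has a non-Euclidean blow-up norm $N$. Composing $u$ with an invertible linear map, we may assume that $H=\frac12N^2$ is either of class $C^1$ or satisfies \eqref{eq:corner}.

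Under (i) we may take $p\ge2$, since $W_p$ increases with $p$. Under (i) or (ii), Proposition~\ref{prop:static} or~\ref{prop:dynamic} then gives \eqref{Tp} for some $p\in[2,\infty)$. This contradicts Proposition~\ref{prop:corner} or~\ref{prop:smooth}. Under (iii), Propositions~\ref{prop:grad} and~\ref{prop:gradrigid} give a contradiction.

The last assertion follows from $W_1\le W_p$ and $W_2\le W_{\Ch,*}\le W_{\Ch}$.
\end{proof}

Recall that a space has the Sobolev-to-Lipschitz property if every $f\in\V$ with $|\rmD f|\le1$ has a $1$-Lipschitz representative.

\begin{corollary}[Characterization of $\RCD(K,\infty)$ spaces]\label{cor:rcd}
Let $X$ be as in (II), with $\supp\m=X$, and let $K\in\R$. The following are equivalent:
\begin{itemize}
\item[(i)] $X$ is an $\RCD(K,\infty)$ space;
\item[(ii)] $X$ has the Sobolev-to-Lipschitz property, and \eqref{eq:introW} holds for all probability densities and all $t>0$;
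\item[(iii)] $X$ has the Sobolev-to-Lipschitz property, and \eqref{eq:introG} holds for all $f\in\cL$ and all $t>0$.
\end{itemize}
\end{corollary}
\begin{proof}
Each condition implies that $\Ch$ is quadratic: (i) by definition, (ii) and (iii) by Theorem~\ref{thm:main}. For quadratic $\Ch$ the algebra $\cL$ is dense in the Hilbert space $\V$, so \eqref{eq:introG} extends from $\cL$ to $\V$. The equivalence of the three conditions is then \cite[Cor.~4.18]{AGS15}.
\end{proof}

\begin{remark}
The Sobolev-to-Lipschitz property cannot be omitted. For a purely atomic measure of full support on $[0,1]$ one has $\Ch\equiv0$, so \eqref{eq:introW} and \eqref{eq:introG} hold with $K=0$.
\end{remark}

\begin{corollary}[Extended spaces]\label{cor:ext}
Let $X$ be as in (I), with $(X,\sfd)$ complete and $L^2(X,\m)$ separable. Then $\sfP$ is $K$-contractive for $W_{\Ch}$ if and only if \eqref{eq:introG} holds for all bounded $f\in\V$ with bounded slope. In this case $\Ch$ is a strongly local Dirichlet form, and $\sfP$ satisfies the Evolution Variational Inequality with constant $K$ for the entropy, relative to $W_{\Ch}$.
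\end{corollary}
\begin{proof}
Either condition makes $\Ch$ quadratic, by Theorem~\ref{thm:main}. It is then a strongly local Dirichlet form with carr\'e du champ $|\rmD f|^2$ \cite[Thm.~12.8]{AES}. For such forms the remaining assertions are \cite[Thm.~10.14, Cor.~11.3]{AES}.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Normed spaces}
Endow $\R^n$ with any norm and with the Lebesgue measure. Then $\Ch(f)=\int\|\rmd f\|_*^2\dd x$. Dilations show that the Lipschitz constant of $\sfP_t$ for $W_p$ does not depend on $t>0$. Theorem~\ref{thm:main} therefore gives a dichotomy, for all $t>0$ and $1\le p<\infty$:
\[
\sup_{\rho\ne\sigma\in\cD}\frac{W_p(\sfP_t\rho,\sfP_t\sigma)}{W_p(\rho,\sigma)}=
\begin{cases}1&\text{if the norm is Euclidean},\\+\infty&\text{otherwise}.\end{cases}
\]
The theorem of \cite{OS} says that the supremum exceeds $1$, for $p=2$ and smooth strongly convex non-Euclidean norms.

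\subsection{Finsler manifolds}
On a compact reversible Finsler manifold with a smooth positive measure, the Cheeger energy is quadratic only if the metric is Riemannian. Hence \eqref{eq:introC} holds for some $C$ and $K$ if and only if the manifold is Riemannian. Lower bounds on the Finsler Ricci curvature do not help.

\subsection{A contractive heat flow with branching geodesics}
Geodesics do not branch in $\RCD(K,N)$ spaces with $N<\infty$ \cite{Deng}, and $\RCD(K,\infty)$ spaces are essentially non-branching \cite{RS}. The following construction, for which we know no reference, shows that the word ``essentially'' is needed.

\begin{proposition}
Let $K\in\R$ and let $g_0$ be a continuous Riemannian metric on $S^2$. Then $(S^2,\sfd_{g_0})$ embeds isometrically in a compact $\RCD(K,\infty)$ space with full support. In particular, such spaces can contain branching geodesics.
\end{proposition}
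\begin{proof}
Let $R$ be the diameter of $g_0$. Approximate $g_0$ uniformly by a strictly increasing sequence of smooth metrics, and interpolate. This gives a smooth family $(g_r)_{0<r<R}$ with
\[
\partial_rg_r<0,\qquad(1-4r^2/R^2)\,g_0\le g_r\le g_0,\qquad g_r=(R-r)^2g_{\rm round}\ \text{ near }r=R .
\]
Let $X$ be the closed three-dimensional ball with the continuous metric $\rmd r^2+g_r$, which is smooth in the interior; the boundary is $\{r=0\}$. If a curve joins two boundary points at $g_0$-distance $l\le R$ and has maximal depth $r$, its squared length is at least
\[
4r^2+(1-4r^2/R^2)\,l^2\ge l^2 .
\]
So the boundary is isometrically embedded.

In the interior, the function $b=(R-r)^2$ is smooth, with positive definite Hessian $2\,\rmd r^2-(R-r)\partial_rg_r$. Choose a smooth convex increasing $\Theta:[0,R^2)\to[0,\infty)$ whose derivative grows so fast that
\[
\mathrm{Ric}+\mathrm{Hess}\,\Theta(b)\ge\mathrm{Ric}+\Theta'(b)\,\mathrm{Hess}\,b\ge K ,
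\]
and put $\m=\e^{-\Theta(b)}\mathrm{vol}$. Each $X_\delta=\{r\ge\delta\}$ is a compact weighted manifold with convex boundary, hence an $\RCD(K,\infty)$ space \cite{Han}. It is a $1$-Lipschitz retract of $X$. Thus $X_\delta\to X$ in the measured Gromov--Hausdorff sense as $\delta\downarrow0$, and $X$ is $\RCD(K,\infty)$ by stability \cite[Sec.~6]{AGS14b}.

For the last assertion take $g_0=(1+|y|)^2\rmd x^2+\rmd y^2$ in a chart. The half $\{y\ge0\}$ is locally isometric to the exterior of the unit disc in the plane, and folding by $y\mapsto|y|$ preserves lengths. A short arc of $\{y=0\}$ can therefore be continued as a minimizing geodesic both along the circle and along its tangent line.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Allaire} G.~Allaire, \emph{Homogenization and two-scale convergence}, SIAM J. Math. Anal. \textbf{23} (1992), 1482--1518.

\bibitem{AES} L.~Ambrosio, M.~Erbar, G.~Savar\'e, \emph{Optimal transport, Cheeger energies and contractivity of dynamic transport distances in extended spaces}, Nonlinear Anal. \textbf{137} (2016), 77--134. Statements are numbered as in the arXiv version of June 2015.

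\bibitem{AGS14a} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Calculus and heat flow in metric measure spaces and applications to spaces with Ricci bounds from below}, Invent. Math. \textbf{195} (2014), 289--391.

\bibitem{AGS14b} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. \textbf{163} (2014), 1405--1490.

\bibitem{AGS15} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Bakry--\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds}, Ann. Probab. \textbf{43} (2015), 339--404.

\bibitem{Attouch} H.~Attouch, \emph{Variational convergence for functions and operators}, Pitman, 1984.

\bibitem{Brezis} H.~Br\'ezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland, 1973.

\bibitem{Deng} Q.~Deng, \emph{H\"older continuity of tangent cones in $\mathrm{RCD}(K,N)$ spaces and applications to non-branching}, arXiv:2009.07956.

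\bibitem{Gigli} N.~Gigli, \emph{Nonsmooth differential geometry: an approach tailored for spaces with Ricci curvature bounded from below}, Mem. Amer. Math. Soc. \textbf{251} (2018), no.~1196.

\bibitem{GSV} N.~Gigli, K.~Suzuki, S.~Vincini, \emph{Pyramids and extended metric measure spaces}, arXiv:2607.26626.

\bibitem{Han} B.-X.~Han, \emph{Measure rigidity of synthetic lower Ricci curvature bound on Riemannian manifolds}, Adv. Math. \textbf{373} (2020), 107327.

\bibitem{Kuwada} K.~Kuwada, \emph{Duality on gradient estimates and Wasserstein controls}, J. Funct. Anal. \textbf{258} (2010), 3758--3774.

\bibitem{Mosco} U.~Mosco, \emph{Composite media and asymptotic Dirichlet forms}, J. Funct. Anal. \textbf{123} (1994), 368--421.

\bibitem{OS} S.~Ohta, K.-T.~Sturm, \emph{Non-contraction of heat flow on Minkowski spaces}, Arch. Ration. Mech. Anal. \textbf{204} (2012), 917--944.

\bibitem{RS} T.~Rajala, K.-T.~Sturm, \emph{Non-branching geodesics and optimal maps in strong $CD(K,\infty)$-spaces}, Calc. Var. Partial Differential Equations \textbf{50} (2014), 831--846.

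\bibitem{vRS} M.-K.~von Renesse, K.-T.~Sturm, \emph{Transport inequalities, gradient estimates, entropy and Ricci curvature}, Comm. Pure Appl. Math. \textbf{58} (2005), 923--940.

\bibitem{Stefani} G.~Stefani, \emph{Generalized Bakry--\'Emery curvature condition and equivalent entropic inequalities in groups}, arXiv:2008.13731.

\bibitem{SY} K.~Suzuki, T.~Yokota, \emph{Stability of synthetic Ricci curvature lower bounds for inverse limit extended metric measure spaces}, arXiv:2606.14322.

\end{thebibliography}

\end{document}
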